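\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Extreme heights in planar dimer models]
{Extreme heights and multiplicative chaos in planar dimer models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the height function of a periodic planar dimer model in a generic liquid phase, for instance a random lozenge or domino tiling of the plane. We prove that its largest deviation from the mean in a region of size $N$ is $(\sqrt2/\pi+o(1))\log N$, and that its exponential converges to Gaussian multiplicative chaos in the whole subcritical range. Both results come from asymptotics for exponential moments with arbitrary real charges. We obtain these from the determinantal structure and a theorem of Lee--Yang type which holds on every planar bipartite graph.
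\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Non-intersecting paths and dimer height functions}
A family of non-intersecting lattice paths can be viewed as the level lines of a random surface. When the law of the paths is a product of determinants, the paths form a determinantal process in space and time, \cite{Jo}, \cite{OR}. One example in \cite{Jo} is a system of non-intersecting random walks of positive density on $\mathbb{Z}$. Its surface is the height function of a lozenge tiling, and more generally every planar bipartite dimer model has a height function and determinantal correlations. In the liquid phase the height has logarithmic variance and behaves on large scales like the Gaussian free field, \cite{Ke}, \cite{KOS}. In this paper we ask how far the surface gets from its mean.

Convergence to the free field does not answer this question. It describes deviations of order $\sqrt{\log N}$ at a point, whereas the maximum is of order $\log N$ and depends on events of polynomially small probability. For the discrete Gaussian free field the maximum was found in \cite{BDG} and the number of high points in \cite{Da}. The maximum is also known for uniformly convex real-valued gradient fields, \cite{BW}, and up to constant factors for the integer-valued Gaussian field at high temperature, \cite{Wi}. The closest results concern random matrices. The extremes of the eigenvalue counting function and the associated chaos measures were found in \cite{CFLW}, and there are space-time versions for non-intersecting Brownian motions, \cite{BF}, \cite{Kel}. As far as we know, the leading constant of the maximum and the convergence to real multiplicative chaos have been open for dimers, even for uniform domino or lozenge tilings of the plane.

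Let $G$ be a connected, simple, bipartite plane graph with bounded faces and positive edge weights. Assume that it is invariant under a colour-preserving action of $\mathbb{Z}^2$, and that the quotient is finite with equally many white and black vertices. Let $K(w,b)$ be a real periodic Kasteleyn matrix. Write the vertices as $(w_0,y)$ and $(b_0,x)$ with $x,y\in\mathbb{Z}^2$, and set
\[
\hat K(\theta)(w_0,b_0)=\sum_xK((w_0,0),(b_0,x))e^{ix\cdot\theta},\qquad P(\theta)=\det\hat K(\theta).
\]
We assume throughout:
\begin{itemize}
\item[(L)] $P$ has exactly two zeros $\theta_0\neq-\theta_0$ on $(\mathbb{R}/2\pi\mathbb{Z})^2$, and the numbers $\alpha_j=-i\partial_jP(\theta_0)$, $j=1,2$, are linearly independent over $\mathbb{R}$.
\end{itemize}
Define
\begin{equation}\label{Kinv}
K^{-1}((b_0,x),(w_0,y))=\frac1{4\pi^2}\int_{[-\pi,\pi]^2}\hat K(\theta)^{-1}(b_0,w_0)e^{i(x-y)\cdot\theta}d\theta ,
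\end{equation}
and for edges $e=wb$, $e'=w'b'$ put $L(e,e')=K(w,b)K^{-1}(b,w')$. By \cite{KOS} there is an ergodic Gibbs measure on perfect matchings $M$ of $G$ with
\begin{equation}\label{det}
\mathbb{P}[e_1,\dots,e_m\in M]=\det(L(e_j,e_l))_{j,l=1}^m
\end{equation}
for distinct edges. This measure is extremal, i.e. its tail $\sigma$-field is trivial, \cite[Ch.~8--9]{Sh}. After a magnetic field is absorbed in the weights, every liquid Gibbs measure satisfies (L), except for the finitely many slopes at which the two zeros merge in a real node, \cite{KOS}. For the hexagonal and square lattices with their smallest periods there are no exceptions.

We draw $G$ in $\mathbb{C}$ so that $x\in\mathbb{Z}^2$ acts as translation by $\alpha_1x_2-\alpha_2x_1$. Each face and each edge is identified with a point inside it, chosen periodically, and $f(z)$ denotes the face containing $z$. If a dual path $\pi$ crosses the edge $e$, let $\varepsilon(e)=1$ if the white endpoint is on its left and $\varepsilon(e)=-1$ otherwise. The {\it centred height function} is defined by $h(f_0)=0$ at a fixed face $f_0$ and
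\begin{equation}\label{height}
h(f')-h(f)=\sum_{e\in\pi}\varepsilon(e)\bigl(1_{e\in M}-\mathbb{P}[e\in M]\bigr),
\end{equation}
where $\pi$ is any dual path from $f$ to $f'$. Fix a non-empty bounded open set $\Omega\subset\mathbb{C}$, and let $\mathcal{F}_N$ be the set of faces that meet $N\Omega$.

\begin{theorem}\label{Tmax}
As $N\to\infty$,
\[
\frac1{\log N}\max_{f\in\mathcal{F}_N}h(f)\to\frac{\sqrt2}{\pi}
\]
in probability. If $0<\lambda<\sqrt2/\pi$, then also
\[
\frac1{\log N}\log\#\{f\in\mathcal{F}_N\,;\,h(f)\ge\lambda\log N\}\to2-\pi^2\lambda^2
\]
in probability. The same statements hold for $-h$.
\end{theorem}

The constants do not depend on the graph, the weights or the slope. As an example, consider the non-intersecting Bernoulli walks of density $\rho\in(0,1)$ in \cite[sect.~2.3]{Jo}, with both step probabilities positive. They are the paths of a liquid lozenge measure. Label them $x_k(t)$ in increasing order, with $x_0(0)\le0<x_1(0)$, and let $\tau$ be the mean displacement per step.

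\begin{corollary}\label{Cwalk}
As $N\to\infty$, in probability,
\[
\frac1{\log N}\max_{|k|,|t|\le N}\Bigl|x_k(t)-\frac k\rho-\tau t\Bigr|\to\frac{\sqrt2}{\pi\rho}.
\]
\end{corollary}

The high points are described more precisely by a random measure. Set $g=\sqrt2\,\pi h$, let $\nu$ be the uniform probability measure on $\Omega$, and define
\[
g_N(z)=g(f(Nz))-\int g(f(Nx))\,d\nu(x).
\]
Let $\Gamma$ be the Gaussian free field in the plane, with covariance $-\log|z-z'|$, normalized to have $\nu$-average zero. Let $\Gamma_k(z)$ be its average over the disc with centre $z$ and radius $e^{-k}$. For $|\gamma|<2$ the measures $e^{\gamma\Gamma_k(z)}dz/\E e^{\gamma\Gamma_k(z)}$ on $\Omega$ converge in probability, as $k\to\infty$, to the {\it Gaussian multiplicative chaos} $\mu^\gamma$, and $\mu^\gamma(\Omega)>0$ almost surely, \cite{Ka}, \cite{Be}, \cite{RV}.

\begin{theorem}\label{Tchaos}
Let $|\gamma|<2$ and $d\mu_N^\gamma=e^{\gamma g_N(z)}dz/\E e^{\gamma g_N(z)}$ on $\Omega$. For any bounded continuous functions $\chi_1,\dots,\chi_m$ on $\Omega$,
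\[
\Bigl(\int_\Omega\chi_jg_N\,dz,\int\chi_j\,d\mu_N^\gamma\Bigr)_{j=1}^m\to\Bigl(\Gamma(\chi_j),\int\chi_j\,d\mu^\gamma\Bigr)_{j=1}^m
\]
in distribution as $N\to\infty$.
\end{theorem}

These three results are proved in section 5. We do not obtain the expected $\log\log N$ correction to the maximum, and we do not treat the nodal slopes or bounded domains such as the hexagon.

\subsection{Exponential moments and zeros of partition functions}
Our approach partly resembles that of Johansson, \cite{Jo}. He writes the expectation of a multiplicative functional of the paths, at several times, as a Fredholm determinant. He then uses cancellations in the moments of linear statistics to control an interface well enough to take its supremum. We use similar tools for the whole surface, but a fixed number of moments is no longer enough. We need the determinant itself, far from the region where its logarithm can be expanded.

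A finitely supported real function $\phi$ on the faces is {\it neutral} if $\sum_f\phi(f)=0$. Write $\br z=1+|z|$ and
\[
g(\phi)=\sum_f\phi(f)g(f),\qquad Q(\phi,\phi')=-\sum_{f,f'}\phi(f)\phi'(f')\log\br{f-f'}.
\]

\begin{theorem}\label{Texp}
There is a function $c(\gamma,f)$, locally bounded in $\gamma\in\mathbb{R}$ and periodic in $f$, with the following property. Fix $A\ge1$ and $0<\delta\le1$. Uniformly over neutral $\phi$ with $\|\phi\|_1\le A$ and support of diameter at most $AN$,
\begin{equation}\label{expa}
\log\E e^{g(\phi)}=\tfrac12Q(\phi,\phi)+o(\log N).
\end{equation}
Suppose in addition that $\phi=\sum_{j=1}^k\gamma_j\delta_{f_j}+\psi$, where $0\le k\le A$, $|\gamma_j|\le A$, $\|\psi\|_\infty\le N^{-\delta}$ and $|f_j-f_l|\ge N^\delta$ for $j\neq l$. Then, uniformly,
\begin{equation}\label{expb}
\log\E e^{g(\phi)}=\tfrac12Q(\phi,\phi)+\sum_{j=1}^kc(\gamma_j,f_j)+O(1/\log N).
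\end{equation}
\end{theorem}

With $\psi=0$ this is the Coulomb gas formula
\[
\E e^{\sum_j\gamma_jg(f_j)}\sim\prod_je^{c(\gamma_j,f_j)}\prod_{j<l}|f_j-f_l|^{-\gamma_j\gamma_l}
\]
for arbitrary real charges with sum zero. For lozenge tilings and faces on one lattice line the left side is a Toeplitz determinant, and the formula is a case of the Fisher--Hartwig asymptotics, \cite{Bas}. For imaginary charges on isoradial graphs such formulas were proved by Dub\'edat, \cite{Du}.

The step from cumulants to exponential moments rests on the next theorem. For an edge $e$ of a plane bipartite graph, let $e^-$ and $e^+$ be the faces on its two sides, ordered so that the crossing from $e^-$ to $e^+$ has $\varepsilon(e)=1$. For a finitely supported function $J$ on the edges put
\begin{equation}\label{curl}
\partial J(F)=\sum_{e\,;\,e^+=F}J(e)-\sum_{e\,;\,e^-=F}J(e).
\end{equation}
This is the alternating sum of $J$ around the face $F$.

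\begin{theorem}\label{TLY}
Let $H$ be a finite, simple, bipartite plane graph which has a perfect matching. Give the edge $e$ the weight $a(e)e^{iJ(e)}$, where $a(e)>0$ and $J(e)$ is real. If
\begin{equation}\label{LYcond}
\sum_F|\partial J(F)|<2\pi,
\end{equation}
where the sum includes the outer face, then $Z(H)=\sum_M\prod_{e\in M}a(e)e^{iJ(e)}\neq0$.
\end{theorem}

The example of a $4$-cycle shows that $2\pi$ cannot be increased. When $\partial J$ is supported on two faces, the theorem says that a certain polynomial has only real zeros, which is close to the Harnack property in \cite{KOS}. What matters for us is that (\ref{LYcond}) does not depend on the number of faces involved. The use of a zero-free region to extract information from Taylor coefficients is well known, see \cite{Bry} and \cite{Bar}.

The paper is organized as follows. Section 2 contains the proof of theorem \ref{TLY}. In section 3 we estimate the cumulants of the height function, and in section 4 the two are combined to give theorem \ref{Texp}. The chaos measures and the maximum are treated in section 5. Positive constants $c$ and $C$ may change from line to line. They may depend on the weighted graph and on parameters declared to be fixed, but never on $N$ or on the order $m$ of a cumulant.

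\section{Zeros of the partition function}

\subsection{Finite graphs}
If $H'$ is a subgraph of a plane graph $H$, then each face $F'$ of $H'$ is a union of faces of $H$. The edges inside $F'$ cancel in (\ref{curl}), so
\begin{equation}\label{merge}
\partial(J|_{H'})(F')=\sum_{F\subset F'}\partial J(F).
\end{equation}
Hence (\ref{LYcond}) is inherited by subgraphs. The proof below counts angles against Euler's formula. Similar counts are used for discrete one-forms in \cite{GGT} and for circle patterns in \cite{KLRR}.

\begin{proof}({\it Theorem \ref{TLY}}).
Let $H$ be a counterexample with as few edges as possible. It is connected, since $Z$ factorizes over components, and it has more than one edge. Every edge lies in some perfect matching, since otherwise it could be deleted. No edge lies in all perfect matchings, because an adjacent edge would then lie in none. Also, $H$ has no cut vertex $x$. Indeed, $H-x$ would have exactly one odd component, and the edges from $x$ to the other components would lie in no perfect matching. Thus every face is bounded by a cycle.

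Let $\omega(e)$ be the total weight of the perfect matchings that contain $e$. The graph $H\setminus e$ has a perfect matching, so minimality gives
\[
\omega(e)=Z(H)-Z(H\setminus e)=-Z(H\setminus e)\neq0.
\]
At each vertex $x$ we have
\begin{equation}\label{div}
\sum_{e\ni x}\omega(e)=Z(H)=0.
\end{equation}

Choose Kasteleyn signs, \cite{Kas}, so that their product around each bounded face with $2k$ edges is $(-1)^{k+1}$. Since the number of vertices is even, Euler's formula shows that this holds for the outer face too. Let $K_H$ be the matrix of signed weights. All perfect matchings enter $\det K_H$ with the same sign. Therefore $\det K_H=0$ and $\omega(wb)=\pm K_H(w,b)\operatorname{adj}K_H(b,w)$, with one global sign. The adjugate of a singular matrix has rank at most one, so $\omega(wb)=v(w)K_H(w,b)u(b)$ for some $u$ and $v$. If $e_1,\dots,e_{2k}$ are the edges around a face $F$, then $u$ and $v$ cancel in the alternating product, and
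\begin{equation}\label{face}
\prod_{j=1}^k\Bigl(-\frac{\omega(e_{2j})}{\omega(e_{2j-1})}\Bigr)\in-e^{\pm i\partial J(F)}\,\mathbb{R}_{>0}.
\end{equation}

A {\it corner} is a vertex of a face together with the two edges $e,e'$ of that face which meet there. Give it the angle $\beta=|\operatorname{Arg}(-\omega(e')/\omega(e))|\in[0,\pi]$. By (\ref{face}), the angles at the white corners of $F$ add up to at least $\pi-|\partial J(F)|$. The same is true for the black corners.

On the other hand, $\pi-\beta$ is the angle between $\omega(e)$ and $\omega(e')$. By (\ref{div}) the numbers $\omega(e)$, $e\ni x$, do not lie in an open half-plane through the origin. A closed path of length less than $2\pi$ on the unit circle stays in an open half-circle. Hence the sum of $\pi-\beta$ over the corners at $x$ is at least $2\pi$.

Let $n_0,n_1,n_2$ be the numbers of vertices, edges and faces. There are $2n_1$ corners, so
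\[
2\pi n_1=\sum\beta+\sum(\pi-\beta)\ge2\pi n_2-2\sum_F|\partial J(F)|+2\pi n_0.
\]
Since $n_0-n_1+n_2=2$, this contradicts (\ref{LYcond}).
\end{proof}

\subsection{The infinite graph}

\begin{proposition}\label{Pstrip}
If $\phi$ is neutral and $\lambda\in\mathbb{C}$ satisfies $|\im\lambda|\,\|\phi\|_1<\sqrt2$, then $\E e^{\lambda g(\phi)}\neq0$.
\end{proposition}

\begin{proof}
Join $f_0$ to each face in the support of $\phi$ by a dual path. By (\ref{height}),
\[
g(\phi)=\sum_eJ(e)1_{e\in M}+\text{const},
\]
where $J$ is finitely supported and $\partial J=\sqrt2\,\pi\phi$. Condition on $M$ outside a finite set $\Lambda$ of edges. By the Gibbs property, the conditional law is the dimer measure on a finite subgraph of $G$. The conditional expectation of $e^{\lambda g(\phi)}$ is therefore a non-zero multiple of the partition function of this subgraph with the weights multiplied by $e^{\lambda J(e)}$. By (\ref{merge}) and theorem \ref{TLY}, it has no zeros in the strip.

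Let $\Lambda$ increase to the set of all edges. Since the tail is trivial, the conditional law of the finitely many edges in the support of $J$ converges almost surely to the unconditional one. Thus our zero-free functions converge locally uniformly to $\E e^{\lambda g(\phi)}$. The limit equals $1$ at $\lambda=0$, and Hurwitz's theorem completes the proof.
\end{proof}

\section{Cumulants}
Let $\kappa_m(X)$ be the $m$th cumulant of $X$ and $\kappa(X_1,\dots,X_m)$ the joint cumulant. In this section we prove the following estimate.

\begin{proposition}\label{Pcum}
For each $m\ge2$ there is a function $U_m$ of $m$ faces such that
\begin{equation}\label{Ubound}
|U_m(f_1,\dots,f_m)|\le(Cm)^{Cm}\br{\diam\{f_1,\dots,f_m\}}^{-1/2}
\end{equation}
and, for every neutral $\phi$,
\begin{equation}\label{Urep}
\kappa_m(g(\phi))=1_{m=2}\,Q(\phi,\phi)+\sum_{f_1,\dots,f_m}U_m(f_1,\dots,f_m)\prod_{j=1}^m\phi(f_j).
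\end{equation}
\end{proposition}

The basic cancellation is due to Kenyon, \cite{Ke}, and bounded higher cumulants of height differences appear in \cite{GMT}. We also need the decay in the diameter and the dependence on $m$.

\subsection{The kernel}
Set $k(z)=1/z$ for $z\neq0$ and $k(0)=0$. The first formula in the next lemma is the asymptotic formula of \cite[sect.~4]{KOS}. The flow $\omega$ is the one that gives the circle pattern in \cite{KLRR}.

\begin{lemma}\label{Lker}
There are bounded functions $u$ on the black and $v$ on the white vertices such that, for all edges $e=wb$ and $e'=w'b'$,
\begin{equation}\label{asym}
K^{-1}(b,w')=\pm2\re\frac{u(b)v(w')k(e-e')}{2\pi i}+O(\br{e-e'}^{-2}).
\end{equation}
Put $\omega(e)=v(w)K(w,b)u(b)$ and $\tilde\omega(e)=\overline{v(w)}K(w,b)u(b)$. For every dual path $\pi$ from $f$ to $f'$,
\begin{equation}\label{prim}
\sum_{e\in\pi}\varepsilon(e)\omega(e)=\pm(f'-f)+O(1),\qquad\sum_{e\in\pi}\varepsilon(e)\tilde\omega(e)=O(1).
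\end{equation}
The two signs depend only on $G$ and $K$.
\end{lemma}

\begin{proof}
By (L) the adjugate of $\hat K(\theta_0)$ has rank one, with entries $\hat u(b_0)\hat v(w_0)$. Set $u(b_0,x)=\hat u(b_0)e^{ix\cdot\theta_0}$ and $v(w_0,y)=\hat v(w_0)e^{-iy\cdot\theta_0}$. Then $Ku=0$ and $vK=0$.

For small $\vartheta$,
\[
\hat K(\theta_0+\vartheta)^{-1}=\frac{\hat u\hat v}{i(\alpha_1\vartheta_1+\alpha_2\vartheta_2)}+r(\vartheta),
\]
where the derivatives of $r$ of order $l\ge0$ are $O(|\vartheta|^{-l})$. After a smooth cutoff, $r$ contributes $O(|x-y|^{-2})$ to (\ref{Kinv}). The inverse Fourier transform of $1/(i(\alpha_1\vartheta_1+\alpha_2\vartheta_2))$ is the fundamental solution $\pm1/(2\pi i(\alpha_1x_2-\alpha_2x_1))$ of $\alpha_1\partial_1+\alpha_2\partial_2$. The zero $-\theta_0$ contributes the complex conjugate, and we obtain (\ref{asym}).

Since $K$ is real, both $\omega$ and $\tilde\omega$ sum to zero at every vertex. The sums in (\ref{prim}) are therefore increments of two functions $T$ and $O$ on the faces. The flow $\omega$ is periodic. Jacobi's formula for $\partial_jP$ gives $\alpha_j=\sum\omega(e)(x_j-y_j)$, where the sum is over the orbits of edges $e=(w_0,y)(b_0,x)$. Thus $(\alpha_1,\alpha_2)$ is the homology class of $\omega$ on the torus. The increment of $T$ under a translation $x$ is then the intersection number $\pm(\alpha_1x_2-\alpha_2x_1)$, which proves the first half of (\ref{prim}).

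A translation $x$ multiplies $\tilde\omega$ by $e^{2ix\cdot\theta_0}$. It therefore acts on $O$ by $O\mapsto e^{2ix\cdot\theta_0}O+\text{const}$. These affine maps commute, and by (L) they are not all translations. Hence they have a common fixed point, and $O$ is bounded.
\end{proof}

\subsection{Expansion in cycles}
Let $\pi_1,\dots,\pi_m$ be finite dual paths, and let $g(\pi_j)$ be the increment of $g$ along $\pi_j$. Below, $\sigma$ runs over the cyclic permutations of $\{1,\dots,m\}$, and $e_j$ runs over the edges crossed by $\pi_j$, with multiplicity. We call the pairs $(e_j,e_{\sigma(j)})$ {\it links}. Set $p_\sigma=\prod_j\br{e_j-e_{\sigma(j)}}^{-1}$ and
\begin{equation}\label{rem}
\mathcal{R}=\sum_\sigma\sum_{e_1,\dots,e_m}p_\sigma\Bigl(\sum_j\br{e_j-e_{\sigma(j)}}^{-1}+\sum_{j\neq l}1_{e_j=e_l}+\sum_j1_{e_j\text{ first or last in }\pi_j}\Bigr).
\end{equation}

\begin{lemma}\label{Lcyc}
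If $m\ge3$, then $|\kappa(g(\pi_1),\dots,g(\pi_m))|\le(Cm)^{Cm}\mathcal{R}$. If $m=2$, then
\begin{equation}\label{cov}
\kappa(g(\pi_1),g(\pi_2))=-\re\sum_{e_1,e_2}\varepsilon(e_1)\omega(e_1)\varepsilon(e_2)\omega(e_2)k(e_1-e_2)^2+O(\mathcal{R}).
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{det}), $\E\exp(\sum_et_e1_{e\in M})=\det(I+(e^t-1)L)$ for finitely supported $t$. Expanding the logarithm at $t=0$, we find for distinct edges
\begin{equation}\label{cycle}
\kappa(1_{e_1\in M},\dots,1_{e_m\in M})=(-1)^{m-1}\sum_\sigma\prod_jL(e_j,e_{\sigma(j)}).
\end{equation}
In general the cumulant is a sum over the partitions of $\{1,\dots,m\}$ into blocks on which $e_j$ is constant. Each partition contributes the right side of (\ref{cycle}) formed with one edge from each block. Since $|L(e,e')|\le C\br{e-e'}^{-1}$, each product is at most $C^mp_\sigma$ for a $\sigma$ that runs through the blocks one after another. So we may use (\ref{cycle}) for all tuples, with a total error of at most $(Cm)^{Cm}\mathcal{R}$.

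Insert (\ref{asym}). Each link contributes a term with $k$, its complex conjugate, or an error. The products that contain an error are covered by the first sum in (\ref{rem}).

Consider a product that contains both $k$ and $\bar k$. For some $j$ the two links at $e_j$ are of different types. The dependence on $e_j$ is then $\varepsilon(e_j)\tilde\omega(e_j)$, or its conjugate, times one factor $k$ and one factor $\bar k$. Sum by parts along $\pi_j$, using (\ref{prim}). When $e_j$ moves one step, the factor of a link $(e,e')$ changes by $O(\br{e-e'}^{-2})$. The resulting terms are covered by the first sum in (\ref{rem}), and the boundary terms by the third.

It remains to consider the products with only $k$, and their conjugates. They give a constant times
\[
\prod_j\varepsilon(e_j)\omega(e_j)\sum_\sigma\prod_jk(e_j-e_{\sigma(j)}).
\]
For $m=2$ this leads to (\ref{cov}), since $g=\sqrt2\,\pi h$. For $m\ge3$ and distinct edges the sum over $\sigma$ vanishes. To see this, fix a cyclic order of $e_1,\dots,e_{m-1}$. Inserting $e_m$ between consecutive edges $e,e'$ multiplies the product by $k(e-e_m)-k(e'-e_m)$, and these factors add up to zero around the cycle. The tuples with repetitions are covered by the second sum in (\ref{rem}).
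\end{proof}

We say that a dual path {\it follows} a curve if it is obtained by marking points at unit spacing along the curve and joining the faces of consecutive points by dual paths of bounded length. Put $d_j=e^{i\pi j/2m}$ for $1\le j\le m$.

\begin{lemma}\label{Lrem}
Suppose that each $\pi_j$ follows a broken line with at most three segments, each parallel or perpendicular to $d_j$. If $\br{\diam\{e_1,\dots,e_m\}}\ge D_0$ for all choices of $e_j\in\pi_j$, then $\mathcal{R}\le(Cm)^{Cm}D_0^{-1/2}$.
\end{lemma}

\begin{proof}
We use two counting bounds. A disc of radius $r$ contains at most $C\br r$ edges of $\pi_j$. For $j\neq l$, at most $Cm\br r^2$ pairs in $\pi_j\times\pi_l$ are within distance $r$, because the segments of the two lines make angles of at least $\pi/2m$.

Fix $\sigma$ and one of the terms in the parenthesis in (\ref{rem}). Consider the tuples with $D\le\br{\diam}<2D$, where $D$ is a power of $2$, and write $\ell=\log(2D)$. Each of the two arcs of the cycle between two most distant edges contains a link with $\br{e-e'}\ge D/m$. Fix these two links, which can be done in at most $m^2$ ways, and bound their factors in $p_\sigma$ by $m/D$ each. The other links form two chains. Once an edge of a chain is fixed, the remaining edges of that chain can be summed one at a time, at a cost $C\ell$ each. There are three cases.

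If the term is an indicator, it leaves at most $Cm$ choices for one of the edges. There are then at most $CD$ choices for an edge in the other chain.

If the term is $\br{e-e'}^{-1}$ for a link inside a chain, that link carries the weight $\br{e-e'}^{-2}$. The sum over its two ends is at most $Cm\ell$, and again there are at most $CD$ choices for an edge in the other chain.

If the term belongs to one of the two removed links, it gives a third factor $m/D$. The ends of this link lie in different chains and can be chosen in at most $CmD^2$ ways.

In all cases the contribution is at most $m^C(C\ell)^mD^{-1}\le(Cm)^{Cm}D^{-1/2}$. Now sum over $D>D_0/2$, over the terms and over $\sigma$.
\end{proof}

\subsection{Choice of paths}

\begin{proof}({\it Proposition \ref{Pcum}}).
Let $m\ge3$. For large $R$ put $B_j=f(Rd_j)$ and
\[
U_m^R(f_1,\dots,f_m)=\kappa(g(f_1)-g(B_1),\dots,g(f_m)-g(B_m)).
\]
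By neutrality and multilinearity, (\ref{Urep}) holds with $U_m^R$ for every $R$. It is enough to prove (\ref{Ubound}) for each fixed tuple and all large $R$, since we can then take a pointwise limit along a subsequence.

Let $\Delta$ be the diameter of the tuple, and let $\ell_j$ be the line through $f_j$ with direction $d_j$. After renumbering we may assume that $|f_1-f_2|=\Delta$ and that $f_1$ is at distance at least $\Delta/2$ from $\ell_1\cap\ell_2$. Then $f_1$ is at distance at least $\Delta/2m$ from $\ell_2$, and in particular from the point $y=\ell_2\cap\ell_3$.

For $j\ge2$, let $\pi_j$ follow $\ell_j$ from $f_j$, and end with a perpendicular segment to $Rd_j$. Let $\pi_1$ begin with a segment of length $\Delta$ perpendicular to $d_1$, directed away from $y$, and then continue in the same way as the others. For large $R$, the broken line of $\pi_1$ stays at distance at least $\Delta/2m$ from $y$.

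Suppose that $e_1,e_2,e_3$ have diameter $r$. If $e_2$ or $e_3$ belongs to a final segment, then $r\ge cR/m$. Otherwise $e_2$, and hence $e_1$, is within $Cm\br r$ of $y$. In both cases $\br r\ge c\br\Delta/m^2$. Lemmas \ref{Lcyc} and \ref{Lrem} now give (\ref{Ubound}).

Let $m=2$, and take $B_1=f(R)$, $B_2=f(-R)$. Assume first that $\Delta=|f_1-f_2|$ exceeds a large constant. For large $R$ we can join $f_1$ to $B_1$ and $f_2$ to $B_2$ by two curves whose points at arc lengths $s_1$ and $s_2$ are at distance at least $c(\Delta+s_1+s_2)$. For instance, let them start in opposite directions and turn along a pair of logarithmic spirals. If $\pi_1,\pi_2$ follow these curves, then $\mathcal{R}=O(1/\Delta)$. By (\ref{prim}) and summation by parts, we can replace $\varepsilon\omega$ in (\ref{cov}) by $\pm dz$ along each curve, again with an error $O(1/\Delta)$. Hence the covariance of $g(f_1)-g(B_1)$ and $g(f_2)-g(B_2)$ is
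\[
-\re\int_{f_1}^{B_1}\!\!\int_{f_2}^{B_2}\frac{dz_2\,dz_1}{(z_1-z_2)^2}+O(1/\Delta)
=-\log\frac{|f_1-f_2||B_1-B_2|}{|f_1-B_2||f_2-B_1|}+O(1/\Delta).
\]
For large $R$ this equals $-\log\br\Delta+\log(R/2)+O(1/\br\Delta)$.

The last expression is also valid for bounded $\Delta$. Indeed, the covariance of two edge indicators is $O(\br{e-e'}^{-2})$, so moving $f_1$ a bounded distance changes the covariance above by $O(1)$. The constant $\log(R/2)$ drops out by neutrality, and we take $U_2$ to be a subsequential limit of the error term.
\end{proof}

\section{Asymptotics}
For neutral $\phi$ define
\[
\Psi_\phi(\lambda)=\log\E e^{\lambda g(\phi)}-\tfrac12\lambda^2Q(\phi,\phi).
\]
By proposition \ref{Pstrip} this is analytic in a strip around the real axis. It vanishes to second order at $0$, and for $m\ge2$ the derivative $\Psi_\phi^{(m)}(0)$ is the last sum in (\ref{Urep}). Fix $A$, and let $S$ be the rectangle $|\re\lambda|<2$, $|\im\lambda|<1/2A$.

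\begin{lemma}\label{Lapriori}
If $\|\phi\|_1\le2A$ and the support of $\phi$ has diameter at most $2AN$, $N\ge2$, then $|\Psi_\phi|\le C\log N$ on $S$.
\end{lemma}

\begin{proof}
Let $Y=h(f)-h(f')$, where $|f-f'|\le2AN$. Up to an additive constant, $Y$ is a bounded non-negative integer. By proposition \ref{Pstrip} its generating polynomial has no zeros with argument in $(-\pi,\pi)$. Hence $Y$ has the law of a sum of independent centred Bernoulli variables, and for real $t$,
\[
\log\E e^{tY}\le(e^{|t|}-1-|t|)\operatorname{Var}Y\le Ce^{|t|}\log N,
\]
by the case $m=2$ of proposition \ref{Pcum}.

The function $\phi$ is a convex combination of functions $\frac12\|\phi\|_1(\delta_f-\delta_{f'})$ with $f,f'$ in its support. By Jensen's inequality,
\[
\re\log\E e^{\lambda g(\phi)}\le\log\E e^{(\re\lambda)g(\phi)}\le C\log N
\]
in the rectangle $|\re\lambda|<3$, $|\im\lambda|<\sqrt2/2A$. The logarithm is analytic there and vanishes at $0$. After a conformal map to the disc, the Borel--Carath\'eodory inequality bounds its modulus by $C\log N$ on $S$. Finally, $|Q(\phi,\phi)|\le C\log N$.
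\end{proof}

\begin{lemma}\label{Lcont}
Let $F$ be analytic on $S$, with $F(0)=0$, $|F|\le B$, and $|F^{(l)}(0)|\le(C_0l)^{C_0l}\epsilon$ for all $l\ge1$. There are $q<1$ and $C$, depending only on $A$ and $C_0$, such that
\[
|F(1)|\le CBq^m+(Cm)^{Cm}\epsilon\qquad\text{for every }m\ge1.
\]
\end{lemma}

\begin{proof}
Let $\Phi$ map the unit disc conformally onto $S$, with $\Phi(0)=0$ and $\Phi(q)=1$, $0<q<1$. Write $F(\Phi(\zeta))=\sum b_l\zeta^l$. Cauchy's estimate gives $|b_l|\le B$. It also shows that the Taylor coefficients of $\Phi^j$ are at most $3^j$ in modulus, so that $|b_l|\le(Cl)^{Cl}\epsilon$. Put $\zeta=q$, and use the second bound for $l\le m$ and the first for $l>m$.
\end{proof}

\begin{proof}({\it Theorem \ref{Texp}}).
Apply lemma \ref{Lcont} to $\Psi_\phi$, with $B=C\log N$ and $\epsilon=1$. This gives $|\Psi_\phi(1)|\le Cq^m\log N+(Cm)^{Cm}$ for every $m$, which proves (\ref{expa}).

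Let $\nu_{f,N}$ be the uniform probability on the faces within distance $N$ of $f$, and put
\[
\phi_{\gamma,f,N}=\gamma(\delta_f-\nu_{f,N}),\qquad c_N(\gamma,f)=\Psi_{\phi_{\gamma,f,N}}(1).
\]
For $\phi$ as in (\ref{expb}), consider
\[
F=\Psi_\phi-\sum_{j=1}^k\Psi_{\phi_{\gamma_j,f_j,N}}.
\]
By lemma \ref{Lapriori}, $|F|\le C\log N$ on $S$. Compute $F^{(m)}(0)$ from (\ref{Urep}), splitting each function into its atoms and the rest. The terms $\gamma_j^mU_m(f_j,\dots,f_j)$ cancel. If two different atoms occur in a term, then $\br{\diam}^{-1/2}\le N^{-\delta/2}$. In all other terms one variable $f$ is summed against $\psi$ or one of the $\gamma_j\nu_{f_j,N}$. Let $f'$ be any other variable. Splitting the sum at $|f-f'|=N^{\delta/2}$, we get
\[
\sum_f|\psi(f)|\br{f-f'}^{-1/2}\le CN^{-\delta}N^{3\delta/4}+CN^{-\delta/4},
\]
and the same bound holds for $\gamma_j\nu_{f_j,N}$. Thus lemma \ref{Lcont} applies with $\epsilon=N^{-\delta/4}$. The choice $m=[(\log\log N)^2]$ gives
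\begin{equation}\label{cN}
\Psi_\phi(1)=\sum_{j=1}^kc_N(\gamma_j,f_j)+O(1/\log N).
\end{equation}

Now let $N\le N'\le N^2$, and use (\ref{cN}) for $\phi=\phi_{\gamma,f,N}$, with $N'$ in place of $N$ and $\delta=1/2$. We find $c_N-c_{N'}=O(1/\log N)$, uniformly for bounded $\gamma$. These errors are summable along $N,N^2,N^4,\dots$. Hence $c_N$ has a limit $c$, and $c_N=c+O(1/\log N)$. Each $c_N$ is continuous in $\gamma$ and periodic in $f$, so $c$ has the stated properties, and (\ref{expb}) follows from (\ref{cN}).
\end{proof}

\section{A limit theorem for the random measures}

\subsection{Convergence to the chaos}
We prove theorem \ref{Tchaos} by the truncated second moment method of Berestycki, \cite{Be}. It was adapted to asymptotically Gaussian fields in \cite{LOS} and \cite{CFLW}. All our estimates hold for $-g$ as well, so we may assume that $0<\gamma<2$. Choose $\alpha\in(\gamma,2\gamma)$ close to $\gamma$, and then $\delta>0$ small, so that
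\begin{equation}\label{param}
\beta=2\gamma-\alpha,\qquad p=\gamma^2-\beta^2/2,\qquad p+\delta\beta^2/2+2\delta<2.
\end{equation}
Note that $p>0$. Set $n=[(1-\delta)\log N]$.

For an integer $0\le a\le n$, let $S_a(z)$ be the average of $g_N$ over the disc with centre $z$ and radius $e^{-a}$. Let $S_*(z)=g_N(z)$, and give the index $*$ the numerical value $\log N$. Then $S_a(z)=g(\phi_a^z)$ for a neutral function $\phi_a^z$. It has supremum norm $O(N^{-2\delta})$, apart from one unit atom when $a=*$. We have
\[
\log\br{f(Nx)-f(Ny)}=\log N+\log(N^{-1}+|x-y|)+O((1+N|x-y|)^{-1}),
\]
and constants do not contribute to $Q$. Therefore, for bounded $z$ and $z'$,
\begin{equation}\label{Qest}
Q(\phi_a^z,\phi_b^{z'})=\min(a,b,\log|z-z'|^{-1})+O(1).
\end{equation}
For fixed $a$ and $b$ the left side also converges, as $N\to\infty$, to the corresponding covariance of $\Gamma$, unless $a=b=*$ and $z=z'$. Here $*$ corresponds to the value of the covariance kernel at the point.

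Put $W_a(z)=e^{\gamma S_a(z)}/\E e^{\gamma S_a(z)}$. Let $\psi$ be a linear combination of a bounded number of functions $\phi_j^x$, $j\neq*$, with bounded coefficients. By (\ref{expb}), used with $\delta/2$,
\begin{multline}\label{tilt}
\E[W_a(z)W_b(z')e^{g(\psi)}]\\=(1+o(1))\exp\bigl(\gamma^2Q(\phi_a^z,\phi_b^{z'})+\gamma Q(\phi_a^z+\phi_b^{z'},\psi)+\tfrac12Q(\psi,\psi)\bigr),
\end{multline}
since the terms $c(\gamma,f)$ cancel against the normalization. This is uniform, except when $a=b=*$ and $|z-z'|<e^{-n}$. In that case (\ref{expa}) gives the same formula with $N^{o(1)}$ in place of $1+o(1)$. The analogous formula with one factor $W_a(z)$ always holds with $1+o(1)$.

Fix a bounded continuous $\chi$ and a large integer $j_0$. Define
\[
\mathcal{E}(z)=\{S_j(z)\le\alpha j\text{ for }j_0\le j\le n\},\qquad I_a=\int_\Omega\chi(z)W_a(z)1_{\mathcal{E}(z)}dz.
\]
Use the bound $1_{S_j>\alpha j}\le e^{(\alpha-\gamma)(S_j-\alpha j)}$ together with (\ref{Qest}) and (\ref{tilt}). For large $N$ we obtain
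\begin{align}
\E[W_a(z)1_{S_j(z)>\alpha j}]&\le Ce^{-(\alpha-\gamma)^2j/2},\label{bad1}\\
\E[W_a(z)W_b(z')1_{S_j(z)>\alpha j}]&\le C_\eta e^{-(\alpha-\gamma)^2j/2}\qquad\text{if }|z-z'|\ge\eta.\label{bad2}
\end{align}

\begin{claim}\label{ClL2}
We have $\lim_{k\to\infty}\limsup_{N\to\infty}\E(I_*-I_k)^2=0$.
\end{claim}

\begin{proof}
Let $k\ge j_0$ and $\eta<e^{-j_0}$. We have to integrate, with signs, the four quantities
\[
E_{ab}(z,z')=\E[W_a(z)W_b(z')1_{\mathcal{E}(z)\cap\mathcal{E}(z')}],\qquad a,b\in\{k,*\}.
\]

Suppose first that $|z-z'|<\eta$. Put $l=\min(a,b,n,[\log|z-z'|^{-1}])\ge j_0$, and bound the indicator by $e^{-\beta(S_l(z)-\alpha l)}$. By (\ref{Qest}), the exponent obtained from (\ref{tilt}) is
\[
\gamma^2Q(\phi_a^z,\phi_b^{z'})-2\beta\gamma l+\tfrac12\beta^2l+\alpha\beta l+O(1)=\gamma^2Q(\phi_a^z,\phi_b^{z'})-\tfrac12\beta^2l+O(1).
\]
Outside the exceptional case this is $pl+O(1)$, so $E_{ab}\le C|z-z'|^{-p}$. In the exceptional case $E_{**}\le N^{p+\delta\beta^2/2+o(1)}$, on a set of pairs of measure $O(N^{-2+2\delta})$. By (\ref{param}), the pairs with $|z-z'|<\eta$ contribute at most $C\eta^{2-p}+o(1)$.

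Suppose next that $|z-z'|\ge\eta$, so that $E_{ab}\le C_\eta$. By (\ref{bad2}) we may drop the conditions with $j>j_1$ from both events, at a cost $C_\eta e^{-cj_1}$. Consider the vector $(S_j(z),S_j(z'))_{j_0\le j\le j_1}$ under the measure $W_a(z)W_b(z')d\mathbb{P}$. By (\ref{tilt}), the total mass of this measure and the Laplace transform of the vector converge as $N\to\infty$. The normalized limit law is Gaussian, with non-degenerate coordinates and a covariance that does not depend on $(a,b)$. As $k\to\infty$, its mean and the total mass tend to those for $(a,b)=(*,*)$. Hence the four truncated quantities have the same limit when first $N\to\infty$ and then $k\to\infty$. They cancel, and dominated convergence gives
\[
\limsup_{k\to\infty}\limsup_{N\to\infty}\E(I_*-I_k)^2\le C\eta^{2-p}+C_\eta e^{-cj_1}.
\]
Let $j_1\to\infty$ and then $\eta\to0$.
\end{proof}

By (\ref{bad1}), $I_a$ differs from $\int_\Omega\chi W_a\,dz$ by at most $Ce^{-cj_0}$ in $L^1$, uniformly in $a$. Since $j_0$ is arbitrary, the claim implies
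\begin{equation}\label{L1}
\lim_{k\to\infty}\limsup_{N\to\infty}\E\Bigl|\int\chi\,d\mu_N^\gamma-\int_\Omega\chi W_k\,dz\Bigr|=0.
\end{equation}

Now fix $k$. By (\ref{expb}) with no atoms, any finite collection of the variables $S_k(z)$ and $\int_\Omega\chi_jg_N\,dz$ converges in distribution to the corresponding averages of $\Gamma$. By (\ref{tilt}), $\limsup_N\sup_{|z-z'|<\eta}\E(W_k(z)-W_k(z'))^2$ tends to $0$ with $\eta$. Thus $\int_\Omega\chi_jW_k\,dz$ is approximated in $L^2$ by finite sums of values of $W_k$, uniformly for large $N$. It follows that these integrals converge, jointly with the $\int_\Omega\chi_jg_N\,dz$, to
\[
\int_\Omega\chi_j(z)\frac{e^{\gamma\Gamma_k(z)}}{\E e^{\gamma\Gamma_k(z)}}\,dz .
\]
As $k\to\infty$ the last expression tends to $\int\chi_j\,d\mu^\gamma$ in probability. Together with (\ref{L1}) this proves theorem \ref{Tchaos}.

\subsection{The maximum}

\begin{proof}({\it Theorem \ref{Tmax}}).
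By (\ref{expb}) and (\ref{Qest}), for each real $\gamma$ and uniformly for bounded $z$,
\begin{equation}\label{one}
\E e^{\gamma g_N(z)}=e^{O(1)}N^{\gamma^2/2}.
\end{equation}
In particular $g_N(f_0/N)/\log N\to0$ in probability. Since
\[
\sqrt2\,\pi h(f(Nz))=g_N(z)-g_N(f_0/N),
\]
it is enough to study the number $T_N(\gamma)$ of faces $f(Nz)\in\mathcal{F}_N$ with $g_N(z)\ge\gamma\log N$.

There are $O(N^2)$ faces in $\mathcal{F}_N$. By (\ref{one}) and Markov's inequality,
\[
\E T_N(\gamma)\le CN^{2-\gamma^2/2}\qquad\text{for }\gamma>0.
\]
This gives the upper bound for $T_N(\gamma)$, and shows that $T_N(\gamma)=0$ with probability tending to one if $\gamma>2$.

For the lower bound let $0<\gamma<\gamma'<2$ and $0<\epsilon<\gamma'-\gamma$. Let $\Omega'$ be the set of $z\in\Omega$ with $|g_N(z)-\gamma'\log N|\le\epsilon\log N$. Using (\ref{one}) at $\gamma'$ and $\gamma'\pm\epsilon$, we get
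\[
\E\mu_N^{\gamma'}(\Omega\setminus\Omega')\le CN^{-\epsilon^2/2}.
\]
By theorem \ref{Tchaos}, $\mu_N^{\gamma'}(\Omega)$ converges in distribution to a strictly positive limit. Hence $\mu_N^{\gamma'}(\Omega')\ge1/\log N$ with probability tending to one. On $\Omega'$ the density of $\mu_N^{\gamma'}$ is at most $CN^{\gamma'^2/2+\gamma'\epsilon}$, and a rescaled face has area $O(N^{-2})$. Therefore
\[
T_N(\gamma)\ge cN^{2-\gamma'^2/2-\gamma'\epsilon}/\log N
\]
with probability tending to one. Letting $\gamma'\downarrow\gamma$, we conclude that $\log T_N(\gamma)/\log N\to2-\gamma^2/2$ in probability for $0<\gamma<2$. In particular $\max g_N/\log N\to2$, where the maximum is over $\mathcal{F}_N$. Put $\gamma=\sqrt2\,\pi\lambda$ to obtain the theorem. The argument for $-h$ is the same.
\end{proof}

\begin{proof}({\it Corollary \ref{Cwalk}}).
The faces of the hexagonal lattice are indexed by $(t,x)\in\mathbb{Z}^2$, and up to a sign the centred height function is
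\[
h(t,x)=\max\{k\,;\,x_k(t)\le x\}-\rho(x-\tau t).
\]
Thus $h(t,x_k(t))=-\rho(x_k(t)-k/\rho-\tau t)$, and $h(t,\cdot)$ is monotone between consecutive walkers. Up to $O(1)$, the maximum in the corollary is therefore $\rho^{-1}$ times the maximum of $|h|$ over the region $|t|\le N$, $x_{-N}(t)\le x\le x_N(t)$.

By theorem \ref{Tmax}, with probability tending to one, $h=O(\log N)$ on the parallelogram $|t|<2N$, $|x-\tau t|<2N/\rho$. On this event $x_{\pm N}(t)=\tau t\pm N/\rho+O(\log N)$ for $|t|\le N$. So our region lies inside this parallelogram and contains its dilation by the factor $1/4$. Theorem \ref{Tmax} gives the same limit for both.
\end{proof}

\end{document}
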